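\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\newcommand{\R}{\mathbb R}
\newcommand{\BE}{\mathbb E}
\newcommand{\BF}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\pl}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\Mi}{\mathring M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Instantaneously Complete Ricci Flows\\ on Manifolds with Boundary}
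\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The interior of every compact Riemannian manifold with boundary of dimension
at least three is shown to be the initial value of a Ricci flow which is
complete at all positive times. Nothing is assumed about the curvature or the
shape of the boundary. In contrast to the case of surfaces, there are always
uncountably many such flows. Their curvature at infinity is prescribed by a
tensor field on the boundary.
\end{abstract}

\section{Introduction}

The classical existence theorems for the Ricci flow, due to
R.S.~Hamilton~\cite{Ham82} for closed manifolds and to W.-X.~Shi~\cite{Shi89}
for complete manifolds of bounded curvature, do not cover incomplete initial
metrics. For these, some information has to be supplied at the missing
boundary. P.M.~Topping~\cite{Top10} discovered that on surfaces it suffices to
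demand completeness at every positive time. Such an \emph{instantaneously
complete} Ricci flow starts from every Riemannian surface, as G.~Giesen and
P.M.~Topping~\cite{GT11} have shown, and it is unique~\cite{Top15}.

The two-dimensional theory rests on the fact that the flow is a scalar equation
for a conformal factor. The extensions to higher dimensions that we know of also
concern flows which reduce to one scalar equation.
M.B.~Schulz~\cite{Sch19}, \cite{Sch20} treats the Yamabe flow, and S.~Huang,
M.-C.~Lee, and L.-F.~Tam~\cite{HLT19} the K\"ahler--Ricci and Chern--Ricci
flows. Apart from the K\"ahler case and from products and other symmetric
examples, the existence of instantaneously complete Ricci flows in dimension
three or higher has, to our knowledge, been open. This is so even for smoothly
bounded domains in~$\R^3$.

Several neighboring results should be mentioned. R.~Hochard~\cite{Hoc16} and
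M.~Simon and P.M.~Topping~\cite{ST21} complete a metric by a conformal change
near the boundary and then apply Shi's theorem. This alters the initial value.
E.~Bahuaud~\cite{Bah11} and J.~Qing, Y.~Shi, and J.~Wu~\cite{QSW13} flow
conformally compact metrics, which are complete from the outset.
P.~Gianniotis~\cite{Gia16} and T.-K.A.~Chow~\cite{Cho22} impose boundary
conditions, so that the boundary stays at finite distance.

Here we solve the existence problem for all compact manifolds with boundary, and
we show that on each of them Topping's uniqueness theorem has no counterpart.
The guiding idea comes from H.~Amann's work on transmission
problems~\cite{Ama20}. He pushes a singular set to infinity by a singular change
of the metric. The result is a manifold of bounded geometry, on which a
degenerate parabolic problem becomes a uniform family of standard ones. We do
this with the boundary, at the time-dependent scale~$\sqrt t$. The additional
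difficulty is that the singular metric is no longer an auxiliary object. It has
to solve the Ricci flow up to a sufficiently small error.

The strategy of inserting a self-similar solution and controlling the remainder
by the maximum principle is that of P.~Gianniotis and F.~Schulze~\cite{GS18} for
conical points and of L.~Lavoyer~\cite{Lav23} for edges. Their models are
positively curved, whereas ours are negatively curved.

\section{The Main Result}

Let $(M,g_0)$ be a smooth compact connected Riemannian manifold of dimension
$n=m+1\ge3$ with nonempty boundary~$\Gamma$. We write $\Mi$ for its interior,
$x$ for the distance to~$\Gamma$, and $\gamma$ for the induced metric
on~$\Gamma$. By~$c$ we denote positive constants which may change from line to
line, and $g\sim g'$ means $g/c\le g'\le cg$. The curvature operator is
normalized so that its eigenvalues on a space form equal the sectional
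curvature.

A \emph{boundary datum} is a smooth field~$K$ of self-adjoint endomorphisms
of~$T\Gamma$ whose eigenvalues $k_1\le\dots\le k_m$ satisfy
\begin{equation}\label{R.K}
k_1^2+\dots+k_m^2=1,\qquad k_m<2k_1
\end{equation}
at each point. In particular, $k_1>0$. The \emph{isotropic} datum
$K=m^{-1/2}\,\mathrm{id}$ is always available.

\begin{theorem}\label{thm-R}
For each boundary datum~$K$ there exist $T>0$ and a smooth solution of
\[
\pl_tg=-2\Ric(g)\ \text{ on }\Mi\times[0,T],\qquad g(0)=g_0,
\]
with the following properties.
\begin{itemize}
\item[\rm(i)] For $0<t\le T$ the metric $g(t)$ is complete and
$|\Rm(g(t))|\le c/t$.
\item[\rm(ii)] Let $0<t\le T$ and $y\in\Gamma$. As $p\to y$, the eigenvalues of
the curvature operator of~$g(t)$ at~$p$ converge to
\[
-\frac{k_i(y)k_j(y)}{2t},\qquad 1\le i\le j\le m.
\]
\item[\rm(iii)] If $K$ is isotropic, then all sectional curvatures of $g(t)$
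tend to $-1/(2mt)$ at~$\Gamma$, and
\[
g(t)\sim\Bigl(1+\frac t{x^2}\Bigr)g_0\quad\text{uniformly on }\Mi\times[0,T].
\]
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor-R}
For some $T>0$ there are uncountably many Ricci flows on $\Mi\times[0,T]$ which
start at~$g_0$, satisfy~{\rm(i)}, and are pairwise non-isometric at each
positive time.
\end{corollary}

\begin{proof}
Since $m\ge2$, there is a smooth trace-free self-adjoint field~$K'$ with
$\max|K'|=1$, where $|K'|^2=\tr(K'^2)$. For $0\le\delta<1/3$,
$K_\delta:=(1+\delta K')/|1+\delta K'|$ is a boundary datum. By~(ii), the upper
limit at infinity of the scalar curvature of the corresponding metric $g(t)$ is
\[
-\frac1{2t}\Bigl(1+\min_\Gamma(\tr K_\delta)^2\Bigr)
=-\frac1{2t}\Bigl(1+\frac{m^2}{m+\delta^2}\Bigr).
\]
This isometry invariant determines~$\delta$. For some integer~$j$, uncountably
many of these flows exist on $[0,1/j]$.
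\end{proof}

\begin{remarks}
(a) The theorem applies to each relatively compact smooth domain in any
Riemannian manifold of dimension at least three.

(b) If $n=2$, then \eqref{R.K} leaves only $K=1$, in agreement
with~\cite{Top15}.

(c) We do not claim that $K$ determines the flow among all flows satisfying (i)
and~(ii), nor that the inequality in~\eqref{R.K} is necessary.
\end{remarks}

By~(iii), the isotropic flow produces by itself a singular metric of the type
$g_0/\rho^2$ on which~\cite{Ama20} is based, with $\rho=x/\sqrt{x^2+t}$.

The proof is a competition between two powers of~$t$. Near a boundary point the
flow resembles a self-similar solution which emerges from a flat half-space. We
show that linear perturbations of this model grow at most like~$t^\theta$ with
$\theta<1$. Inserting the model into~$M$ causes a relative error of
order~$t^{1/2}$, which is too large. We remove it by ordinary differential
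equations. The remaining relative error is of order~$t$, and this suffices.

Section~\ref{sec-M} contains the model flows and their first order correction.
In Section~\ref{sec-S} we attach an end to~$M$ and define an approximate
solution, which is estimated in Section~\ref{sec-U}. Section~\ref{sec-MR}
provides a maximal regularity theorem by which approximate Ricci flows are
deformed into exact ones. In the last section we return to~$\Mi$ and prove
Theorem~\ref{thm-R}.

\section{Model Cases}\label{sec-M}

Consider metrics $g=ds^2+G(s,t)$ on the product of an interval with~$\Gamma$,
and put $S:=\frac12G^{-1}\pl_sG$. The equations of Gauss, Codazzi, and Riccati
give
\begin{gather*}
\Ric(\pl_s,\pl_s)=-\pl_s\tr S-\tr S^2,\qquad
\Ric(\pl_s,\cdot)=\dv_GS-d\tr S,\\
G^{-1}\Ric|_{T\Gamma}=G^{-1}\Ric(G)-\pl_sS-(\tr S)S.
\end{gather*}
Here $d$ and $\dv_G$ act on~$\Gamma$, and $\cdot$ stands for a vector tangent
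to~$\Gamma$. Let $X=(\xi+\tr S)\pl_s+Y$, where $Y$ is tangent to~$\Gamma$. Then
the \emph{error} $E:=\pl_tg+2\Ric(g)+L_Xg$ has the components
\begin{align}
E(\pl_s,\pl_s)&=2(\pl_s\xi-\tr S^2),\label{M.E1}\\
E(\pl_s,\cdot)&=2\dv_GS-d\tr S+d\xi+G(\pl_sY,\cdot),\label{M.E2}\\
\tfrac12G^{-1}E|_{T\Gamma}&=\tfrac12G^{-1}\pl_tG+\xi S-\pl_sS
+G^{-1}\bigl(\Ric(G)+\tfrac12L_YG\bigr).\label{M.E3}
\end{align}
If $E=0$, then the pull-back of~$g$ by the flow of~$X$ is a Ricci flow.

\begin{lemma}\label{lem-M.P}
There are smooth functions $P\colon\R\to(0,1/\sqrt2)$ and
$q\colon\R\to(-\infty,0)$ such that
\begin{equation}\label{M.P}
P'=qP,\qquad q'=P^2-\tfrac12,\qquad
q(\sigma)+\frac\sigma2=-\int_\sigma^\infty P^2,
\end{equation}
and $(P,q)\to(1/\sqrt2,0)$ as $\sigma\to-\infty$. Moreover,
$2q^2=z-1-\log z$ with $z:=2P^2$.
\end{lemma}

\begin{proof}
The right side of $z'=-z\sqrt{2(z-1-\log z)}$ is smooth and negative on $(0,1)$,
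and its reciprocal is integrable neither at~$0$ nor at~$1$. So there is a
solution on~$\R$ which decreases from~$1$ to~$0$. Put $P:=\sqrt{z/2}$ and
$q:=z'/2z$. Then $P'=qP$, and differentiation of $2q^2=z-1-\log z$ gives
$q'=P^2-1/2$. As $q$ is negative and decreasing, $P$ decays exponentially
at~$+\infty$. Hence $q+\sigma/2$ has a limit there, which is made zero by a
translation.
\end{proof}

We set $\Phi(\sigma):=\int_\sigma^\infty P$. Since $q\le-\sigma/2$, the
functions $P$, $\Phi$, and $q+\sigma/2$ have Gaussian decay at~$+\infty$,
together with all their derivatives. As $\sigma\to-\infty$, $\Phi$ grows
linearly and the derivatives of $P$ and $q$ stay bounded. From now on
\[
\sigma:=s/\sqrt t,\qquad \phi:=\Phi(\sigma),\qquad
Q:=t^{-1/2}(q+\sigma/2),\qquad D:=\pl_t+Q\pl_s.
\]
Then $tD\sigma=q$, and \eqref{M.P} implies
\begin{equation}\label{M.phi}
\phi_s=-t^{-1/2}P,\qquad D\phi=\phi_{ss}=-t^{-1}qP,\qquad Q_s=\phi_s^2.
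\end{equation}
Suppose for a moment that $\Gamma=\R^m$ and that $K$ is a constant diagonal
matrix. By \eqref{M.E1}--\eqref{M.E3}, the metric
\begin{equation}\label{M.g}
ds^2+\sum_{i=1}^me^{2k_i\phi}\,dy_i^2
\end{equation}
has error zero for $\xi=Q$ and $Y=0$. This is the model flow. Its curvature
tensor is $t^{-1}\cR(\sigma,K)$, where $\cR$ is diagonal in the obvious
orthonormal frame, with sectional curvatures
\begin{equation}\label{M.R}
\kappa_{0i}=k_iqP-k_i^2P^2,\qquad \kappa_{ij}=-k_ik_jP^2\quad(1\le i\ne j\le m).
\end{equation}
For a general self-adjoint~$K$ we define $\cR(\sigma,K)$ by \eqref{M.R} in an
eigenbasis. It is a polynomial in $K$, $qP$, and~$P^2$.

For $m=1$, \eqref{M.g} is one of the expanding solitons classified
in~\cite{PT23}. Its end at $s=-\infty$ is asymptotic to a solvable Ricci
soliton~\cite{Lau11}. Solitons with such symmetries are studied
in~\cite{Lot07} and~\cite{Tho24}, and we claim no novelty for the ansatz.

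Curvature tensors act on symmetric $2$-tensors by
$(\mathring Rh)_{ab}:=R_{acbd}h^{cd}$, the sign being such that
$\mathring Rg=\Ric$. The next lemma is the source of the exponent~$\theta$.

\begin{lemma}\label{lem-M.R}
For each boundary datum there exists $\theta_0\in(0,1)$ such that
\[
2\bigl\langle\mathring{\cR}(\sigma,K(y))h,h\bigr\rangle\le\theta_0|h|^2
\]
for all $\sigma\in\R$, $y\in\Gamma$, and symmetric~$h$.
\end{lemma}

\begin{proof}
In an eigenbasis,
\[
\langle\mathring{\cR}h,h\rangle
=\sum_{a\ne b}\kappa_{ab}(h_{aa}h_{bb}-h_{ab}^2)=P^2I_1+|q|P\,I_2,
\]
where $I_2=2\sum_ik_i(h_{0i}^2-h_{00}h_{ii})$ and
\[
I_1=2\sum_ik_i^2(h_{0i}^2-h_{00}h_{ii})
+\sum_{i\ne j}k_ik_j(h_{ij}^2-h_{ii}h_{jj}).
\]
From $\sum k_i^2=1$ we get $I_2\le|h|^2$ and
\begin{align*}
|h|^2-I_1={}&\sum_ik_i^2(h_{00}+h_{ii})^2+\sum_{i<j}(k_jh_{ii}+k_ih_{jj})^2\\
&+2\sum_i(1-k_i^2)h_{0i}^2+\sum_{i\ne j}(1-k_ik_j)h_{ij}^2 .
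\end{align*}
This form is positive definite, because $m\ge2$ and all $k_i$ are positive.
By compactness of~$\Gamma$, $I_1\le\lambda|h|^2$ with some $\lambda<1$. Thus
\[
2\langle\mathring{\cR}h,h\rangle
\le\Bigl(\lambda z+\sqrt{z(z-1-\log z)}\Bigr)|h|^2 .
\]
The factor on the right is continuous on $[0,1]$ and equals $0$ at $z=0$.
Since $-\log z\le(1-z)/z$, it is at most $\lambda z+1-z<1$ for $0<z\le1$.
\end{proof}

We turn to the first order correction. Let $\cS$ be the space of smooth
functions, or families of sections of a vector bundle over~$\Gamma$, on
$\R\times\Gamma$ such that each derivative is bounded by
$c\,e^{-\Phi/2}(1+\sigma_+)^{-j}$ for every~$j$. It is invariant under
multiplication by $P$ and~$q$. A prime denotes~$\pl_\sigma$.

\begin{lemma}\label{lem-M.L}
Let $\mu\ge1/2$, let $C$ be a smooth field of nonnegative self-adjoint
endomorphisms of a Euclidean bundle over~$\Gamma$, and put
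\[
\cL u:=-u''+qu'+(\mu+P^2C)u .
\]
If $f$ vanishes for $\sigma\le1$ and all its derivatives are $O(e^{-\sigma})$,
then $\cL u=f$ has a unique solution in~$\cS$.
\end{lemma}

\begin{proof}
Fix~$y$ and diagonalize $C(y)$. The functions $b_1:=e^{-\Phi/2}$ and
$b_2:=e^{-\sigma/2}$ satisfy
\[
-b_1''+qb_1'=-\tfrac14P^2b_1,\qquad -b_2''+qb_2'\ge-\tfrac14b_2 .
\]
So $\cL b_i\ge b_i/4$. Put $b:=\min\{b_1,b_2\}$. Solving Dirichlet problems on
growing intervals and using the maximum principle, we find for each
continuous~$f$ with $|f|\le b$ a solution with $|u|\le cb$. It is the only
solution vanishing at~$\pm\infty$. Thus $\cL$ has a bounded inverse on the
space of continuous functions which are $O(b)$. By the resolvent identity this
inverse depends smoothly on~$y$. Hence all $y$-derivatives of~$u$ are $O(b)$.

The equation and interpolation on intervals of length $1/c(1+|q|)$ show that
their first $\sigma$-derivatives are $O((1+\sigma_+)b)$. By differentiating the
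equation, each further $\sigma$-derivative costs at most another factor
$1+\sigma_+$.
\end{proof}

We fix $\vt\in C^\infty(\R,[0,1])$ with $\vt=0$ for $\sigma\le1$ and $\vt=1$
for $\sigma\ge2$. We write $aW:=[K,W]$. On self-adjoint endomorphisms, $a^2$ is
self-adjoint with the eigenvalues $(k_i-k_j)^2\ge0$.

\begin{proposition}\label{pro-M.W}
Let $B$ be a smooth field of self-adjoint endomorphisms of~$T\Gamma$. There are
a self-adjoint $W(\sigma,y)$ and a function $Z(\sigma,y)$ with
\[
\wt W:=W-\sigma\vt B\in\cS,\qquad Z'\in\cS,\qquad Z(-\infty,\cdot)=0,
\]
which solve
\begin{equation}\label{M.W}
\tfrac12W+qW'-W''+P^2a^2W=ZPK,\qquad Z'=-2P\tr(KW').
\end{equation}
\end{proposition}

\begin{proof}
(1) Write $B=B^\perp+\tr(KB)K$. Apply Lemma~\ref{lem-M.L} with $\mu=1/2$,
$C=a^2$, and $f=-\cL(\sigma\vt B^\perp)$. This is possible, since
$f=-(q+\sigma/2+\sigma P^2a^2)B^\perp$ for $\sigma\ge2$. We obtain
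$W^\perp\in\sigma\vt B^\perp+\cS$ with $\cL W^\perp=0$. The function
$\tr(KW^\perp)$ lies in~$\cS$ and solves a homogeneous scalar equation of the
same type. So it vanishes.

(2) In the same way, with $\mu=C=1$, we find $v\in\vt(1+\sigma^2/2)+\cS$ such
that
\[
v''-qv'=(1+P^2)v .
\]
Put $w:=P\int_{-\infty}^\sigma v/P$, so that $w'=qw+v$. Then
$\wt w:=w-\sigma\vt$ equals $P\int_{-\infty}^\sigma\wt v/P$, where
$\wt v:=v-(\sigma\vt)'+q\sigma\vt\in\cS$. Hence $|\wt w|\le ce^{-\Phi/2}$ for
$\sigma\le0$. For $\sigma\ge0$ the monotonicity of~$P$ and $q\le-\sigma/2$ give
\[
|\wt w(\sigma)|\le e^{-3\sigma^2/16}\int_\R|\wt v|+\int_{\sigma/2}^\infty|\wt v| .
\]
Together with $\wt w'=q\wt w+\wt v$ this shows $\wt w\in\cS$.

Define $\zeta$ by $P\zeta:=\frac12w+qw'-w''=(1-P^2)w-v'$. Then
$\zeta(-\infty)=0$ and
\[
P\zeta'=(P\zeta)'-qP\zeta=-2qP^2w+(1-P^2)v-(v''-qv')=-2P^2w' .
\]
So $W:=W^\perp+\tr(KB)\,wK$ and $Z:=\tr(KB)\,\zeta$ have the asserted
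properties.
\end{proof}

\section{The Singular Manifold}\label{sec-S}

We choose $\ell>0$ such that the normal exponential map identifies
$\{x\le3\ell\}$ with $[0,3\ell]\times\Gamma$. There, with $s=x$,
\[
g_0=ds^2+\gamma\bigl((1+2sB+2s^2B_1(s))\,\cdot,\cdot\bigr),
\]
where $B$ and $B_1$ are smooth and self-adjoint. We attach a half-cylinder and
obtain the manifold without boundary
\[
\wh M:=M\cup_\Gamma\bigl((-\infty,0]\times\Gamma\bigr).
\]
The coordinate~$s$ is extended to all of~$\wh M$ by $s:=x$ on~$M$.

Let $(W,Z)$ be given by Proposition~\ref{pro-M.W} for this~$B$. On
$(-\infty,3\ell)\times\Gamma$ we set
\begin{gather}
\eta:=\sqrt t\,W(\sigma)+\eta_1,\qquad \eta_1:=\vt(\sigma)s^2B_1(s),\qquad
H:=1+2\eta,\label{S.eta}\\
G:=\gamma\bigl(e^{\phi K}He^{\phi K}\,\cdot,\cdot\bigr).\label{S.G}
\end{gather}
Since $H=(1-\vt)+\vt(1+2sB+2s^2B_1)+2\sqrt t\,\wt W$, there is $T_0>0$ such that
$H\sim1$ for $0<t\le T_0$.

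Next we define the tangential part of the vector field~$X$. We cover~$\Gamma$
by finitely many coordinate patches, on whose closures there are smooth
$\gamma$-orthonormal frames $(\ve_i)$. Endomorphisms such as $K$ and~$\eta$ are
identified with their matrices in these frames. For $\varphi\ge0$ the vector
fields
\[
e_i:=e^{-\varphi K}\ve_i
\]
are orthonormal for $G_\varphi:=\gamma(e^{2\varphi K}\cdot,\cdot)$. The matrix
of~$K$ in the frame $(e_i)$ is again~$K$. Let $\Xi_\varphi$ and $Y_\varphi$ be
the vector fields on~$\Gamma$ given by
\begin{equation}\label{S.Y}
G_\varphi(\Xi_\varphi,\cdot)=2\dv_{G_\varphi}K-d\tr K,\qquad
Y_\varphi:=\int_\varphi^\infty\Xi_\tau\,d\tau .
\end{equation}
By \eqref{R.K} we can fix $\beta$ with
\[
0<\beta<\min\bigl\{1/2,\ \min_\Gamma(2k_1-k_m)\bigr\}.
\]
A function of $(\varphi,y)$ is called \emph{decaying} if it is
$O(e^{-\beta\varphi})$ together with all its derivatives.

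\begin{lemma}\label{lem-S}
The entries of $e^{-\varphi K}$, the structure functions defined by
$[e_i,e_j]=\sum_l\omega_{ij}^le_l$, and the components of $\Xi_\varphi$ and
$Y_\varphi$ in the frame $(e_i)$ are decaying.
\end{lemma}

\begin{proof}
We use Duhamel's formula
$\pl_ye^{\varphi K}=\int_0^\varphi e^{(\varphi-\tau)K}(\pl_yK)e^{\tau K}d\tau$
repeatedly. It shows that the derivatives of order~$j$ of $e^{\varphi K}$ and
of $e^{-\varphi K}$ at~$y$ are bounded by
\[
c(1+\varphi)^je^{k_m(y)\varphi}\quad\text{and}\quad
c(1+\varphi)^je^{-k_1(y)\varphi},
\]
respectively. Each $\omega_{ij}^l$ is a sum of products of a smooth function
of~$y$, one entry of $e^{\varphi K}$, and two entries of $e^{-\varphi K}$ or of
its first derivatives. So it is decaying by the choice of~$\beta$. By Koszul's
formula the same holds for the connection coefficients of~$G_\varphi$, and hence
for the component vector $\Xi(\varphi)$ of~$\Xi_\varphi$. The component vector
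of $Y_\varphi$ is $\int_0^\infty e^{-\tau K}\Xi(\varphi+\tau)\,d\tau$.
\end{proof}

Let $\chi(s)$ be a smooth cut-off function with values in $[0,1]$ which is~$1$
for $s\le\ell$ and $0$ for $s\ge2\ell$. On $\wh M\times(0,T_0]$ we define
\begin{equation}\label{S.g}
\begin{gathered}
\wh g:=\chi\,(ds^2+G)+(1-\chi)g_0,\qquad \wh\phi:=\chi\phi,\\
X:=\chi\,\bigl((Q+Z+\tr S)\pl_s+Y_\phi\bigr),\qquad
E:=\pl_t\wh g+2\Ric(\wh g)+L_X\wh g .
\end{gathered}
\end{equation}
Each $\wh g(t)$ is complete, since $M$ and $\Gamma$ are compact. The functions
$\Phi$, $q+\sigma/2$, $\wt W$, $Z'$, and $1-\vt$ decay rapidly at
$\sigma=+\infty$, with all derivatives. Therefore
\begin{equation}\label{S.0}
\wh g,\ X,\ E,\ \wh\phi\text{ extend smoothly to }\Mi\times[0,T_0],
\text{ and }\wh g(0)=g_0 .
\end{equation}

\section{Uniform Estimates}\label{sec-U}

By \eqref{S.0}, only the region $\{s\le\ell\}\times(0,T_0]$ needs attention. We
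work there with the frame $(\pl_s,e_1,\dots,e_m)$, where now $\varphi=\phi$. In
this frame $\wh g$ has the matrix $\mathrm{diag}(1,H)$.

Let $\cB$ be the algebra of smooth functions which remain bounded under
arbitrary repeated application of
\[
\sqrt t\,\pl_s,\qquad tD,\qquad \pl_{y_1},\dots,\pl_{y_m}.
\]
Let $\cB_\beta$ be the ideal of those for which all these derivatives, including
the function itself, are $O(e^{-\beta\phi})$. A tensor belongs to one of these
classes if its frame components do. We write $\equiv$ for equality
modulo~$\cB_\beta$.

On functions of~$\sigma$, the first two operators act as $\pl_\sigma$ and
$q\pl_\sigma$. Moreover, $tDs=\sqrt t\,(q+\sigma/2)$. Hence $\sqrt t$, $P$,
$qP$, and~$K$ belong to~$\cB$, and $\cB_\beta$ contains
\begin{itemize}
\item the space $\cS$ and the function $Z$;
\item $F(\phi,y)$, if $F$ is decaying;
\item $u(\sigma)f(s,y)$, if $f$ is smooth on $[0,\ell]\times\Gamma$, $u$
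vanishes for $\sigma\le1$, and $u'$ is a Schwartz function.
\end{itemize}
We have $\eta=\vt(sB+s^2B_1)+\sqrt t\,\wt W$. Using $s=\sqrt t\,\sigma$ and
\eqref{M.phi}, we read off
\begin{gather}
\eta,\quad\eta_s,\quad\phi_s\eta,\quad\sqrt t\,\phi_{ss}\eta\ \in\cB_\beta,
\label{U.eta}\\
D\eta_1,\quad\pl_s^2\eta_1,\quad\phi_s\pl_s\eta_1,\quad\phi_s^2\eta_1\
\in\cB_\beta .\label{U.eta1}
\end{gather}
Consequently,
\begin{equation}\label{U.H}
H^{-1}\in\cB,\qquad \phi_s(H^{-1}-1)=-2H^{-1}\phi_s\eta\in\cB_\beta .
\end{equation}
By Lemma~\ref{lem-S}, $e_i$ maps $\cB$ into~$\cB_\beta$, and the connection
coefficients of $G$ and $G_\phi$ lie in~$\cB_\beta$. Thus
\begin{equation}\label{U.G}
\nabla^G\cB\subset\cB_\beta,\qquad \Rm(G),\ Y_\phi,\ L_{Y_\phi}G\in\cB_\beta .
\end{equation}

For $\pl\in\{\pl_s,D\}$, \eqref{S.G} shows that $\frac12G^{-1}\pl G$ has the
matrix
\begin{equation}\label{U.dG}
(\pl\phi)K+H^{-1}\bigl(\pl\eta+(\pl\phi)\,a\eta\bigr).
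\end{equation}
In particular, $S$ has the matrix $\phi_sK+S_1$, where
\[
S_1:=H^{-1}J,\qquad J:=\eta_s+\phi_sa\eta,\qquad J,S_1\in\cB_\beta .
\]
Taking the $s$-dependence of the frame into account, $\pl_sS$ has the matrix
\begin{equation}\label{U.dS}
\phi_{ss}K+\pl_sS_1-\phi_saS_1 .
\end{equation}

\begin{proposition}\label{pro-U.E}
$E\in\cB_\beta$.
\end{proposition}

\begin{proof}
We use \eqref{M.E1}--\eqref{M.E3} with $\xi=Q+Z$ and $Y=Y_\phi$.

(1) Since $\tr K^2=1$ and $\tr(Ka\eta)=0$, \eqref{U.eta1} and \eqref{U.H} give
\[
\tr S^2\equiv\phi_s^2+2\phi_s\tr(KJ)\equiv\phi_s^2+2\phi_s\tr(KW').
\]
By \eqref{M.phi} and \eqref{M.W}, the right side equals $Q_s+Z_s$. Hence
$E(\pl_s,\pl_s)\equiv0$.

(2) By \eqref{U.G} we may replace $S$ by $\phi_sK$ in \eqref{M.E2} and omit
$d\xi=dZ$. The function $\phi_s$ is constant along~$\Gamma$. So $\phi_s$ times
the difference of the connections of $G$ and $G_\phi$ is a contraction of
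$H^{-1}$ with $\nabla^{G_\phi}(\phi_s\eta)$, which lies in~$\cB_\beta$. Also
$\pl_sY=-\phi_s\Xi_\phi$ and $\phi_s(G-G_\phi)\equiv0$. Therefore
\[
E(\pl_s,\cdot)\equiv
\phi_s\bigl(2\dv_{G_\phi}K-d\tr K-G_\phi(\Xi_\phi,\cdot)\bigr)=0 .
\]

(3) By \eqref{U.G}, the right side of \eqref{M.E3} is
$\frac12G^{-1}DG-\pl_sS+ZS$ modulo~$\cB_\beta$. From \eqref{U.dG},
\eqref{U.eta}, and \eqref{U.H} we get
\begin{align*}
\tfrac12G^{-1}DG&=\phi_{ss}K+H^{-1}(D\eta+\phi_{ss}a\eta),\\
\pl_sS_1&\equiv H^{-1}(\eta_{ss}+\phi_{ss}a\eta+\phi_sa\eta_s),\\
\phi_saS_1&\equiv H^{-1}(\phi_sa\eta_s+\phi_s^2a^2\eta),\\
ZS&\equiv H^{-1}Z\phi_sK .
\end{align*}
Together with \eqref{U.dS} and \eqref{U.eta1} this yields
\begin{align*}
\tfrac12G^{-1}E|_{T\Gamma}
&\equiv H^{-1}\bigl(D\eta-\eta_{ss}+\phi_s^2a^2\eta+Z\phi_sK\bigr)\\
&\equiv t^{-1/2}H^{-1}\bigl(\tfrac12W+qW'-W''+P^2a^2W-ZPK\bigr).
\end{align*}
The last expression vanishes by \eqref{M.W}.
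\end{proof}

\begin{proposition}\label{pro-U.R}
The operators $\sqrt t\,\nabla^{\wh g}$ and $t(\pl_t+L_X)$ preserve the classes
$\cB$ and~$\cB_\beta$. Moreover,
\begin{equation}\label{U.R}
t\Rm(\wh g)-\cR(\sigma,K)\in\sqrt t\,\cB_\beta .
\end{equation}
This remains true if the frame $(e_i)$ is orthonormalized by means
of~$H^{-1/2}$.
\end{proposition}

\begin{proof}
We have $[\pl_s,e_i]=-\phi_sKe_i$. So the connection coefficients of~$\wh g$ lie
in $t^{-1/2}\cB$, which proves the assertion for $\sqrt t\,\nabla^{\wh g}$.
Next, $X-Q\pl_s\in t^{-1/2}\cB$, and
\[
[D,\pl_s]=-\phi_s^2\pl_s,\qquad [D,e_i]=-\phi_{ss}Ke_i .
\]
This proves it for $t(\pl_t+L_X)$.

The curvature tensor is determined by the radial part $-(\pl_sS+S^2)$, the
Codazzi part, which is linear in $\nabla^GS$, and the Gauss part, which is
$\Rm(G)$ minus the second exterior power of~$S$. Modulo $t^{-1/2}\cB_\beta$ we
may replace $\pl_sS$ by $\phi_{ss}K$, replace $S$ by $\phi_sK$ in the quadratic
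terms, and omit $\nabla^GS$ and $\Rm(G)$. What is left is $t^{-1}\cR$.
Multiplication by a power of~$H$ changes $t^{-1}\cR$ by an element of
$t^{-1/2}\cB_\beta$, due to \eqref{U.eta}.
\end{proof}

\section{Maximal Regularity}\label{sec-MR}

In this section $\bar g(t)$, $0<t\le T_0$, is a smooth family of complete
metrics on a manifold~$N$ without boundary. Norms, derivatives, and curvatures
refer to~$\bar g(t)$. We put $E:=\pl_t\bar g+2\Ric$ and assume that there are
$\theta\in(0,1)$, $\beta>0$, and a smooth function $\phi\ge0$, proper for
each~$t$, such that for all $j\ge0$
\begin{equation}\label{MR.A}
\begin{aligned}
{\rm(i)}\quad&|\nabla^j\Rm|\le c(j)\,t^{-1-j/2};\\
{\rm(ii)}\quad&2\langle\mathring Rh,h\rangle\le\theta\,t^{-1}|h|^2
 \text{ for all symmetric }h;\\
{\rm(iii)}\quad&t|\pl_t\phi|+\sqrt t\,|\nabla\phi|+t|\nabla^2\phi|\le c;\\
{\rm(iv)}\quad&|\nabla^jE|+t|\nabla^j\pl_tE|\le c(j)\,t^{-j/2}e^{-\beta\phi}.
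\end{aligned}
\end{equation}

We localize by an infinite family of parametrizations with uniform bounds, as
in~\cite{Ama20}. Given $(p,t_0)$ and a $2$-tensor field~$h$, let $h_{p,t_0}$ be
the pull-back of $t_0^{-1}h(t_0\tau)$ by the exponential map of
$t_0^{-1}\bar g(t_0)$ at~$p$. It is considered on
\[
\Omega:=\{|z|\le r_0\}\times[1/2,1]\ \subset\R^n\times\R .
\]
Bounds for the curvature and its derivatives imply bounds for the metric and its
derivatives in normal coordinates. These persist in time if $\pl_t\bar g$ and
its covariant derivatives are bounded~\cite[Sections 2 and~4]{Ham95}. Thus (i)
and~(iv) yield an $r_0>0$ such that $\bar g_{p,t_0}$ is equivalent to the
Euclidean metric and $\pl_z^j\bar g_{p,t_0}$ and $\pl_\tau\pl_z^j\bar g_{p,t_0}$
are bounded, uniformly in $(p,t_0)$. By~(iii), the oscillation of~$\phi$ on the
image of~$\Omega$ is uniformly bounded. Injectivity of the parametrizations is
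not needed.

Fix $\alpha\in(0,1)$. For $\ve>0$ and $T\le T_0$, let $\BE$ and $\BF$ be the
Banach spaces of symmetric $2$-tensor fields on $N\times(0,T]$ with the norms
\begin{align*}
\|h\|_\BE&:=\sup_{p,\ t_0\le T}t_0^{-1}e^{\ve\phi(p,t_0)}
\|h_{p,t_0}\|_{C^{2+\alpha,1+\alpha/2}(\Omega)},\\
\|f\|_\BF&:=\sup_{p,\ t_0\le T}e^{\ve\phi(p,t_0)}
\|f_{p,t_0}\|_{C^{\alpha,\alpha/2}(\Omega)} .
\end{align*}
By a covering argument, $\Omega':=\{|z|\le r_0/2\}\times[3/4,1]$ gives
equivalent norms, uniformly in~$T$.

We need the interior Schauder estimate~\cite[Chapters IV and~VII]{LSU68}. Let a
second order parabolic system $\pl_\tau u+\mathcal Au=f$ have a scalar, uniformly
elliptic principal part and coefficients bounded in
$C^{\alpha,\alpha/2}(\Omega)$. Then
\begin{equation}\label{MR.S}
\|u\|_{C^{2+\alpha,1+\alpha/2}(\Omega')}
\le c\bigl(\|f\|_{C^{\alpha,\alpha/2}(\Omega)}+\|u\|_{L_\infty(\Omega)}\bigr).
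\end{equation}
We apply it to the Lichnerowicz Laplacian
\[
\Delta_Lh:=\Delta h+2\mathring Rh-\Ric\circ h-h\circ\Ric .
\]

\begin{theorem}\label{thm-MR}
Let \eqref{MR.A} be satisfied. There exist $\ve\in(0,\beta]$ and $T_1>0$ such
that $\pl_t-\Delta_L$ is an isomorphism from $\BE$ onto~$\BF$ for each
$T\le T_1$. The norm of its inverse is bounded independently of~$T$.
\end{theorem}

\begin{proof}
(1) Continuity is clear. Suppose $\pl_th-\Delta_Lh=f$. Since
$\pl_t\bar g=E-2\Ric$, the Ricci terms cancel in
\[
(\pl_t-\Delta)|h|^2=-2|\nabla h|^2+4\langle\mathring Rh,h\rangle
+2\langle f,h\rangle-2\langle h\circ h,E\rangle .
\]
Fix $\theta<\theta_1<1$. By (ii), (iv), and Kato's inequality we have, for
small~$T_1$,
\begin{equation}\label{MR.h}
\Bigl(\pl_t-\Delta-\frac{\theta_1}t\Bigr)|h|\le|f|\quad\text{where }h\ne0 .
\end{equation}
By (iii) we can fix $\ve\in(0,\beta]$ so small that $b:=te^{-\ve\phi}$ satisfies
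\begin{equation}\label{MR.b}
\Bigl(\pl_t-\Delta-\frac{\theta_1}t\Bigr)b\ge\frac{1-\theta_1}2\,e^{-\ve\phi}.
\end{equation}

(2) Let $h\in\BE$ and $f=0$, and take $\theta_1<\theta_2<1$. Then
$t^{-\theta_2}|h|$ tends to zero as $t\to0$ and at spatial infinity, uniformly.
By \eqref{MR.h} it has no positive maximum. So $h=0$.

(3) Let $f\in\BF$. Exhaust $N\times(0,T]$ by compact cylinders
$N_j\times[t_j,T]$ with smooth $\pl N_j$. Multiply $f$ by cut-off functions
which vanish near their parabolic boundaries and are eventually~$1$ on each
compact set. The resulting problems with zero initial and Dirichlet data have
classical solutions~$h_j$. By \eqref{MR.h}, \eqref{MR.b}, and the maximum
principle, $|h_j|\le c\|f\|_\BF\,b$. By \eqref{MR.S}, a subsequence converges
locally to a solution~$h$ with the same bound.

The field $h_{p,t_0}$ solves a system on~$\Omega$ with uniformly controlled
coefficients and right side $t_0f_{p,t_0}$. So \eqref{MR.S} gives
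$\|h\|_\BE\le c\|f\|_\BF$.
\end{proof}

Following D.~DeTurck~\cite{DeT83}, we associate with a metric~$g$ the vector
field $V^l:=g^{ij}\bigl(\Gamma_{ij}^l(g)-\Gamma_{ij}^l(\bar g)\bigr)$.

\begin{corollary}\label{cor-MR}
For some $T>0$ there is a smooth family of metrics $g=\bar g+h$ on
$N\times(0,T]$ such that $\pl_tg=-2\Ric(g)+L_Vg$ and
\begin{equation}\label{MR.est}
|h|+\sqrt t\,|\nabla h|+t|\nabla^2h|\le c\,te^{-\ve\phi}.
\end{equation}
\end{corollary}

\begin{proof}
By \cite[Lemma~2.1]{Shi89},
\[
-2\Ric(g)+L_Vg=-2\Ric(\bar g)+\Delta_Lh+\cQ(h).
\]
Here $\cQ(h)$ is a sum of contractions of $h\otimes\nabla^2h$,
$\nabla h\otimes\nabla h$, and $h\otimes h\otimes\Rm$, with coefficients which
are smooth functions of~$h$ for $|h|<1$. So we have to solve
\[
h=(\pl_t-\Delta_L)^{-1}\bigl(\cQ(h)-E\bigr).
\]
By (iv), $\|E\|_\BF\le c$. If $\|h\|_\BE\le r$, then the
$C^{2+\alpha,1+\alpha/2}$ norm of $h_{p,t_0}$ is at most
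$rt_0e^{-\ve\phi(p,t_0)}$, and $t_0\cQ(h)_{p,t_0}$ vanishes to second order
in~$h_{p,t_0}$. Hence
\[
\|\cQ(h)-\cQ(h')\|_\BF\le c\,rT\,\|h-h'\|_\BE
\quad\text{for }\|h\|_\BE,\|h'\|_\BE\le r,
\]
provided $rT$ is small. Choosing first $r$ large and then $T$ small, we obtain a
fixed point from Theorem~\ref{thm-MR} and the contraction principle. It is
smooth for $t>0$ by interior regularity.
\end{proof}

\section{Proof of Theorem~\ref{thm-R}}

(1) \emph{A solution on $\wh M$.} On the half-cylinder the $\pl_s$-component
of~$X$ is bounded by $c(|s|/t+t^{-1/2})$. So the flow of~$X$, started at
time~$T_0$, consists of diffeomorphisms of~$\wh M$ for $0<t\le T_0$. We pull back
$\wh g$ and $\wh\phi$ by this flow. The resulting family has the pull-back
of~$E$ as its error, and $\pl_t$ corresponds to $\pl_t+L_X$.

After decreasing~$T_0$, \eqref{MR.A} is satisfied with any
$\theta\in(\theta_0,1)$. On $\{s\ge\ell\}$ this follows from~\eqref{S.0}. On
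$\{s\le\ell\}$, (i) follows from Proposition~\ref{pro-U.R}, and (ii) from
\eqref{U.R} and Lemma~\ref{lem-M.R}. Condition~(iii) follows from \eqref{M.phi}
and Proposition~\ref{pro-U.R}, and (iv) from Propositions \ref{pro-U.E}
and~\ref{pro-U.R}.

We apply Corollary~\ref{cor-MR} and undo the pull-back. This gives complete
metrics $\wt g=\wh g+h$ on $\wh M\times(0,T]$ with
\begin{equation}\label{P.g}
\pl_t\wt g+L_U\wt g=-2\Ric(\wt g),\qquad U:=X-V .
\end{equation}
Here $h$ satisfies \eqref{MR.est} with respect to $\wh g$ and~$\wh\phi$, and
$|V|\le c\sqrt t\,e^{-\ve\wh\phi}$. Hence $|\Rm(\wt g)|\le c/t$. On
$\{s\le\ell\}$ we get from \eqref{U.R}, in suitable $\wt g$-orthonormal frames,
\begin{equation}\label{P.R}
t\Rm(\wt g)=\cR(\sigma,K)+O\bigl(\sqrt t\,e^{-\ve\phi}\bigr).
\end{equation}

(2) \emph{Smoothness at $t=0$.} In local coordinates on~$\Mi$, \eqref{P.g} reads
\[
\pl_th-\wt g^{ij}\pl_i\pl_jh=F(p,t,h,\pl h),
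\]
where $F$ is smooth up to $t=0$ by~\eqref{S.0}. On compact subsets we have
$h=O(t)$ and $\pl h=O(\sqrt t)$, and $\pl^2h$ and $\pl_th$ are bounded. Thus $h$
and $\pl h$ are H\"older continuous up to $t=0$, and $h(0)=0$. We apply the local
Schauder theory for the Cauchy problem~\cite[Chapter~IV]{LSU68} to the
components of~$h$ and then successively to their derivatives. It shows that
$\wt g$ and $U$ are smooth on $\Mi\times[0,T]$, with $\wt g(0)=g_0$.

(3) \emph{Return to $\Mi$.} As in step~(1), the integral curves of~$U$ exist on
all of $(0,T]$. While such a curve is in $\{s\le\ell\}$, \eqref{S.g} gives
\[
t\dot\sigma=q-P\tr K+O(\sqrt t).
\]
We have $\tr K\ge1$, and $q-P$ is negative with the limits $-1/\sqrt2$
and~$-\infty$. Hence there is $\kappa>0$ such that, for small~$T$,
\begin{equation}\label{P.1}
t\dot\sigma\le-\kappa\quad\text{on }\{s\le\ell\}.
\end{equation}
On~$M$ we have $|U|_{g_0}\le ct^{-1/2}$. So there is $\Lambda>0$ with
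\begin{equation}\label{P.2}
|s(t_2)-s(t_1)|\le\Lambda\bigl(\sqrt{t_2}-\sqrt{t_1}\bigr),\qquad t_1<t_2,
\end{equation}
as long as the curve stays in~$M$. We assume $(\Lambda+1)\sqrt T\le\ell/4$.

Follow an integral curve backward in time. At some $t_2>0$ it satisfies
$s(t_2)\ge(\Lambda+1)\sqrt{t_2}$. Otherwise it would stay in $\{s\le\ell\}$ with
$\sigma<\Lambda+1$, which contradicts \eqref{P.1} as $t\to0$. By \eqref{P.2} it
remains in the compact set $\{x\ge\sqrt{t_2}\}\subset\Mi$ for $t\le t_2$. There
$U$ is smooth up to $t=0$. So every integral curve issues from a point of~$\Mi$
at time~$0$. Conversely, by step~(2), exactly one integral curve issues from each
point of~$\Mi$.

Thus the flow~$\psi_t$ of~$U$, with $\psi_0$ the inclusion, is smooth on
$\Mi\times[0,T]$, and
\[
\psi_t\colon\Mi\to\wh M\ \text{ is a diffeomorphism for }0<t\le T .
\]
By \eqref{P.g}, $g(t):=\psi_t^*\wt g(t)$ is a smooth Ricci flow on
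$\Mi\times[0,T]$ with $g(0)=g_0$. It satisfies~(i).

(4) \emph{Proof of\/ {\rm(ii)}.} If $x(p)<\ell/2$, then the curve $\psi_t(p)$
stays in $\{s<\ell\}$ by~\eqref{P.2}. Let $p\to y\in\Gamma$. For each fixed
$t>0$ the point $\psi_t(p)$ leaves every compact subset of~$\wh M$. Hence
$\sigma\to-\infty$ and $\phi\to\infty$ at $\psi_t(p)$.

Since $G\ge\gamma/c$, the $\Gamma$-component of the curve has $\gamma$-speed at
most $ce^{-\ve\phi}$. By dominated convergence, the $\Gamma$-component of
$\psi_t(p)$ tends to~$y$. Now (ii) follows from \eqref{P.R}, \eqref{M.R}, and
$(P,q)\to(1/\sqrt2,0)$.

(5) \emph{Proof of\/ {\rm(iii)}.} The first assertion is contained in~(ii). If
$x=x(p)\ge\ell/2$, then $\psi_t(p)$ stays in $\{s\ge\ell/4\}$. The curvature is
bounded there, so $g(t)\sim g_0$ at~$p$.

Let $x<\ell/2$. By \eqref{P.1}, $\sigma$ decreases from~$+\infty$ along
$\psi_t(p)$. Let $t_p$ be the time at which it vanishes, and put $t_p:=T$ if
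there is none. If $t_p<T$, then $x\le\Lambda\sqrt{t_p}$ by~\eqref{P.2}. If
$x^2<t_p$, then $\sigma\le1+\Lambda$ at time~$x^2$, so that
$\kappa\log(t_p/x^2)\le1+\Lambda$ by~\eqref{P.1}. Therefore
\begin{equation}\label{P.3}
\max\{1,t/t_p\}\sim1+t/x^2,\qquad 0\le t\le T .
\end{equation}
For isotropic~$K$, the Ricci tensor of~$\cR$ is $-P^2\,\mathrm{id}+O(|q|P)$.
Hence \eqref{P.R} implies, for $0\ne v\in T_p\Mi$,
\[
\Bigl|\,t\,\pl_t\log g(v,v)-\mathbf 1_{\{t>t_p\}}\Bigr|
\le c\Bigl(|q|P+\bigl|P^2-\tfrac12\mathbf 1_{\{\sigma<0\}}\bigr|+\sqrt t\Bigr).
\]
The first two terms on the right are integrable over $\sigma\in\R$, because
$qP=P'$ and $P^2-\frac12=q'$, and $P$ decays rapidly at~$+\infty$. Moreover,
$dt/t\le|d\sigma|/\kappa$. Integration gives $g(t)\sim\max\{1,t/t_p\}\,g_0$
at~$p$, with constants independent of~$p$. By \eqref{P.3} this is the
assertion.\qed

\end{document}
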